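\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{RE}{Running Example}
\def\bQ{\mathbb Q}\def\bR{\mathbb R}\def\bC{\mathbb C}\def\bZ{\mathbb Z}
\def\bH{\mathbb H}\def\bP{\mathbb P}\def\cO{\mathcal O}\def\cE{\mathcal E}
\def\SO{\mathrm{SO}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Superminimal surfaces in closed hyperbolic manifolds]{Variations of Hodge structure and superminimal surfaces in closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The twistor space of hyperbolic $2a$--space is the period domain for the Hodge numbers $(a,1,a)$, and its horizontal curves project to superminimal surfaces. For every $a\ge2$ we construct infinitely many pairwise incommensurable closed hyperbolic $2a$--manifolds that contain a closed immersed superminimal surface with Zariski dense fundamental group. The surfaces come from the middle convolution of uniformizing local systems. The manifolds come from arithmetic ones, cut along crossing hypersurfaces and reglued by involutions.
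\end{abstract}

\maketitle

\section{Introduction}

This paper treats an existence problem that concerns both
\begin{itemize}
\item minimal surfaces in closed hyperbolic manifolds $M=\Gamma\backslash\bH^{2a}$, and
\item horizontal subvarieties of compact quotients $\Gamma\backslash D$ of period domains.
\end{itemize}
The two are linked by the twistor fibration
\[
D\ =\ \SO_0(2a,1)/\mathrm U(a)\ \longrightarrow\ \bH^{2a}.
\]
Here $D$ classifies the polarized Hodge structures with Hodge numbers $(a,1,a)$. Horizontal holomorphic curves in $D$ project to the \emph{superminimal} surfaces, whose spherical counterparts were studied by Calabi \cite{Ca} and Bryant \cite{Br}.

Totally geodesic surfaces are superminimal. \emph{Can a closed hyperbolic manifold contain any other closed superminimal surface?} More strongly, can a compact quotient $\Gamma\backslash D$, with $a\ge 2$, contain a compact horizontal curve with Zariski dense monodromy? Minimizing area does not decide this, because superminimality is an overdetermined condition and $M$ is rigid. Nor can one take hyperplane sections, since $\Gamma\backslash D$ is not algebraic \cite{GRT}. We answer both questions affirmatively, in every even dimension.

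\begin{theorem}\label{T:main}
Let $a\ge2$, and let $F\subset\bR$ be a totally real number field other than $\bQ$. There are a closed oriented hyperbolic manifold $M=\Gamma\backslash\bH^{2a}$, a closed Riemann surface $\Sigma$, and a superminimal immersion $f:\Sigma\to M$ such that
\begin{enumerate}
\item[(a)] $f_*:\pi_1(\Sigma)\to\Gamma$ is injective, with Zariski dense image in $\SO(2a,1)$;
\item[(b)] every finite index subgroup of $\Gamma$ has adjoint trace field $F$.
\end{enumerate}
\end{theorem}

By (a), the surface lies in no proper totally geodesic submanifold. By (b), different fields give incommensurable manifolds.

\subsection*{Earlier work}
We know of no previous example of a closed superminimal surface in a closed hyperbolic manifold, apart from totally geodesic ones. The nearest results concern other ambient spaces. Loftin and McIntosh \cite{LM} describe equivariant superminimal surfaces in $\bH^4$ by Higgs bundles, and Bronstein \cite{Bro} obtains examples in complete $4$--manifolds of infinite volume. The hyperbolic hypergeometric groups of Fuchs, Meiri and Sarnak \cite{FMS} give variations of Hodge structure with monodromy in \emph{non-uniform} hyperbolic lattices. Carlson and Toledo \cite{CT} found a non-geodesic variation of maximal dimension in a noncompact quotient of a different weight two domain. The parallel problem of finding compact curves of higher genus in compact quotients of $\mathrm{SL}_2(\bC)$ was solved by Biswas, Dumitrescu, Heller and Heller \cite{BDHH}.

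\subsection*{Polygons and variations of Hodge structure}
Double an ideal polygon with $m=2a+3$ vertices to get a punctured sphere. Katz's middle convolution \cite{Ka} turns its uniformizing local system into a variation of type $(a,1,a)$ (\S\ref{S:vhs}). The punctures depend transcendentally on the polygon, but the monodromy depends on it rationally (\S\ref{S:poly}). We may therefore choose the polygon over $F$, prescribing it approximately at every real place. Baldi and Lam \cite{BL} also use rational points of Teichm\"uller spaces to produce non-integral variations.

\begin{RE}
Let $a=2$. We take a heptagon over $F$ that is close to the regular one, and whose other conjugates are close to a regular star heptagon. The monodromy preserves a form of signature $(4,1)$ whose other conjugates are definite. The surface $\Sigma$ has genus $49$.
\end{RE}

\subsection*{Necklaces and closed manifolds}
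The monodromy group need not be integral, so there is no evident lattice containing it. However, it has index two in a group with a right-angled fundamental polyhedron whose walls form a necklace, as in \cite{GLT,Ku}. In \S\ref{S:closed} we embed a finite index subgroup of any such group in a cocompact lattice. The construction extends the inbreeding of Agol \cite{Ag}, Belolipetsky--Thomson \cite{BT} and Bergeron--Haglund--Wise \cite{BHW}. There one cuts an arithmetic manifold along disjoint hypersurfaces and doubles. Here the hypersurfaces cross, and each is reglued by a prescribed involution.

\begin{RE}
We cut an arithmetic $4$--manifold along a cycle of seven hypersurfaces and assemble $2^7$ copies of the result. The normal bundle of $\Sigma$ has Euler number $\pm32$. (Surfaces with nonzero normal Euler number in closed hyperbolic $4$--manifolds were first constructed in \cite{MRS}.)
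\end{RE}

\subsection*{Further questions}
The lattices of Theorem \ref{T:main} lie in the $F$--points of an orthogonal group, but we do not claim that they are arithmetic. In \S\ref{S:arith} we give arithmetic examples in dimensions $4$, $6$ and $8$. We do not know whether arithmetic examples exist in all even dimensions.

\section{Preliminaries}

\subsection{The twistor space}\label{S:tw}
Let $\ip{\cdot}{\cdot}$ be a real form of signature $(2a,1)$, and let $\bH^{2a}$ be one sheet of $\ip xx=-1$. In a polarized Hodge structure of type $(a,1,a)$ the real line $H^{1,1}_\bR$ is timelike, so it determines a point of $\bH^{2a}$. This is the map $D\to\bH^{2a}$. A nonconstant map from a Riemann surface to a hyperbolic $2a$--manifold is \emph{superminimal} if it is locally the projection of a horizontal holomorphic map to $D$, that is, of a period map.

For such a projection $f$, horizontality gives $\partial^kf\in H^{0,2}$ for all $k\ge1$, and $\bar\partial\partial f\in H^{1,1}$. Thus $f$ is a branched conformal minimal immersion. The section $f$ trivializes $H^{1,1}$, so the Higgs field on the Hodge bundle $E=H^{2,0}$ is a holomorphic map $\theta:E\to K$ to the canonical bundle. Up to sign, $\theta(e)=\ip e{\partial f}$. Hence
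\begin{equation}\label{E:imm}
\text{$f$ is an immersion if and only if $\theta$ is everywhere surjective.}
\end{equation}

\subsection{Variations of Hodge structure}\label{S:facts}
We need three standard facts on polarized real variations.
\begin{enumerate}
\item[(H1)] A variation on a punctured disc with trivial monodromy extends over the disc \cite{Gr,Sc}.
\item[(H2)] On a compact curve, every quotient line bundle of $E$ has degree $\ge0$, and every line subsheaf of $\ker\theta$ has degree $\le0$. Both follow from the curvature formula of \cite{Gr}.
\item[(H3)] Consider a smooth projective family of curves $C_y$ with disjoint sections. Let $\mathbb W$ be a variation of types $(1,0),(0,1)$ on the complement of the sections, with quasi-unipotent local monodromy. Then the parabolic cohomology groups $H^1(C_y,j_*\mathbb W)$ form a polarized variation of types $(2,0),(1,1),(0,2)$ \cite{Zu,Sa}. For middle convolution, see also \cite{DS}.
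\end{enumerate}

\subsection{Arithmetic lattices}\label{S:lat}
Let $F\subset\bR$ be totally real, $F\ne\bQ$. A quadratic space over $F$ is \emph{admissible} if it has signature $(n,1)$ and is definite at all the other real places. Let $G$ be the group of its real isometries preserving $\bH^n$, and $G(F)$ the subgroup of those defined over $F$. The arithmetic subgroups of $G(F)$ are cocompact lattices. They are residually finite and virtually torsion-free, and $G(F)$ commensurates them. Any $F$--subspace of signature $(k,1)$ is again admissible. We also use:
\begin{enumerate}
\item[(A1)] A convex cocompact subgroup of such an arithmetic lattice is an intersection of finite index subgroups \cite{BHW}.
\item[(A2)] If a subgroup of $G$ acts irreducibly on $\bR^{n,1}$, $n\ge2$, then its Zariski closure contains $\SO(n,1)$ \cite{CG}.
\end{enumerate}

\subsection{Necklaces}
Fix $m\ge5$. Indices are read modulo $m$, and $i,j$ are \emph{distant} if $i-j\not\equiv0,\pm1$. Put
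\[
W\ =\ \langle w_1,\dots,w_m\mid w_j^2=(w_jw_{j+1})^2=1\rangle .
\]
The elements $x_j=w_{j-1}w_j$ generate the index two subgroup
\[
W^+\ =\ \langle x_1,\dots,x_m\mid x_j^2=x_1\cdots x_m=1\rangle ,
\]
which is the orbifold group of a sphere with $m$ cone points of order two. The kernel $W'\subset W^+$ of the abelianization $W\to(\bZ/2)^m$ is a closed surface group.

\begin{definition}
A \emph{necklace} in an admissible quadratic space consists of spacelike $F$--vectors $n_1,\dots,n_m$ and involutions $\sigma_1,\dots,\sigma_m\in G(F)$ such that
\begin{enumerate}
\item[(N1)] $\sigma_jn_j=-n_j$, $\ \sigma_jn_{j\pm1}=n_{j\pm1}$ and $\sigma_j\sigma_{j+1}=\sigma_{j+1}\sigma_j$;
\item[(N2)] $\ip{n_i}{n_j}<-|n_i|\,|n_j|$ for distant $i,j$, and some $o\in\bH^n$ has $\ip o{n_j}>0$ for all $j$.
\end{enumerate}
We write $\rho:W\to G(F)$ for the homomorphism $w_j\mapsto\sigma_j$.
\end{definition}

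By (N1), consecutive hyperplanes $H_j=n_j^\perp\cap\bH^n$ are orthogonal. By (N2), distant ones are a positive distance apart.

\section{Representations attached to polygons}\label{S:poly}

\subsection{The construction}
From now on $m=2a+3\ge7$. Let $k$ be a field of characteristic zero. A \emph{polygon} over $k$ is a tuple $v=(v_1,\dots,v_m)$ of pairwise independent vectors in $k^2$. Write $\omega$ for the determinant and $\omega_{ij}=\omega(v_i,v_j)$. Define a symmetric form $B$ on $k^m$, with basis $\delta_1,\dots,\delta_m$, by
\begin{equation}\label{E:B}
B_{ij}=\omega_{ij}\quad(1\le i<j\le m),\qquad
B_{jj}=\frac{\omega_{j-1,j}\,\omega_{j,j+1}}{\omega_{j-1,j+1}} .
\end{equation}
Let $V$ be the quotient of $k^m$ by the radical of $B$, with the form $\ip{\cdot}{\cdot}=-B$. Define transvections $T_j$ of $k^2$, and reflections $r_j$ of $k^m$ and of $V$, by
\[
T_ju=u-\frac{2\,\omega(v_j,u)}{B_{jj}}\,v_j,\qquad
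r_ju=u-\frac{2B(\delta_j,u)}{B_{jj}}\,\delta_j .
\]
Put $\iota_j=-r_j$ and
\begin{equation}\label{E:n}
n_j\ =\ \Big(\delta_{j-1}-\frac{B_{j-1,j}}{B_{jj}}\,\delta_j\Big)+
\Big(\delta_{j+2}-\frac{B_{j+1,j+2}}{B_{j+1,j+1}}\,\delta_{j+1}\Big)\ \in\ V .
\end{equation}

\begin{proposition}\label{P:alg}
The space $V$ has dimension $2a+1$. The $\iota_j$ act absolutely irreducibly on it, and $\iota_1\cdots\iota_m=1$. There are isometric involutions $\sigma_j$ of $V$ such that $\sigma_j$ fixes $\delta_j$ and $\delta_{j+1}$, $\ \sigma_{j-1}\sigma_j=\iota_j$, and \emph{(N1)} holds.
\end{proposition}

Call a real polygon \emph{convex} if the points $[v_j]\in\bP^1(\bR)=\partial\bH^2$ are in cyclic order.

\begin{proposition}\label{P:neck}
For every totally real $F\subset\bR$ with $F\neq\bQ$, there is a convex polygon over $F$ for which $V$ is admissible and $(n_j,\sigma_j)$ is a necklace.
\end{proposition}

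\subsection{Proofs}

\begin{proof}[Proof of Proposition \ref{P:alg}]
Let $s_j$ be the involution of $k^2$ with $s_jv_j=v_j$ and $s_jv_{j+1}=-v_{j+1}$. Evaluating on $v_j$ and $v_{j+1}$ gives the first identity below, and the second follows because $m$ is odd:
\begin{equation}\label{E:T}
T_j=-s_{j-1}s_j,\qquad T_1\cdots T_m=-1 .
\end{equation}

Let $\pi:k^m\to k^2$ send $\delta_j$ to $v_j$. Lift $T_j$ to $k^m$ by
\[
\tilde T_ju=u-2B_{jj}^{-1}\omega(v_j,\pi u)\,\delta_j .
\]
Let $S$ be the upper triangular matrix with $S+S^t=B$, so that $S-S^t=(\omega_{ij})$. Expanding the products gives the classical identities
\[
\tilde T_1\cdots\tilde T_m=1-S^{-1}(S-S^t)=C,\qquad r_1\cdots r_m=1-S^{-1}B=-C,
\]
where $C=S^{-1}S^t$. The operator $C$ is the identity on $\ker\pi$, and by \eqref{E:T} it induces $-1$ on $k^2$. So it is diagonalizable, and its $(-1)$--eigenspace has dimension two. Since $1+C=S^{-1}B$, that eigenspace is the radical of $B$. Hence $\dim V=m-2$, and on $V$ we have $r_1\cdots r_m=-1$ and $\iota_1\cdots\iota_m=1$.

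A nonzero invariant subspace of $V\otimes\bar k$ fails to be orthogonal to some $\delta_j$, and so contains that $\delta_j$. No entry of $B$ vanishes, so it contains all the $\delta_i$. This proves irreducibility.

Next set $p_j=\iota_1\cdots\iota_j$ and $\delta_j'=p_{j-1}\delta_j$. If $u$ is in the span of $\delta_{l+1},\dots,\delta_m$, then $B(\delta_l,u)=\omega(v_l,\pi u)$ and $\pi r_lu=T_l\pi u$. Together with \eqref{E:T}, this gives for $i<j$
\[
B(\delta_i',\delta_j')=B(\delta_i,\iota_{i+1}\cdots\iota_{j-1}\delta_j)
=\omega(v_i,s_is_{j-1}v_j)=\omega_{ij}.
\]
Also $B(\delta_j',\delta_j')=B_{jj}$. So the triangular change of basis $\delta_j\mapsto\delta_j'$ induces an isometry $\sigma_0$ of $V$. It satisfies $\sigma_0\iota_j\sigma_0^{-1}=p_{j-1}\iota_jp_{j-1}^{-1}$, and by induction $\sigma_0p_j\sigma_0^{-1}=p_j^{-1}$. Therefore $\sigma_0^2\delta_j=p_{j-1}^{-1}\delta_j'=\delta_j$.

It follows that the $\sigma_j=\sigma_0p_j$ are involutions, with $\sigma_m=\sigma_0$ and $\sigma_{j-1}\sigma_j=\iota_j$. Both $\sigma_{j-1}$ and $\sigma_j$ fix $\delta_j$, and they commute because $\iota_j^2=1$.

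The first bracket in \eqref{E:n} is fixed by $\sigma_{j-1}$ and negated by $\iota_j$. The second is fixed by $\sigma_{j+1}$ and negated by $\iota_{j+1}$. So $\sigma_jn_j=-n_j$. In particular $n_j$ is orthogonal to $\delta_j$ and $\delta_{j+1}$. Hence it is negated by $\iota_j$ and $\iota_{j+1}$, and fixed by $\sigma_{j\pm1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:neck}]
\emph{Signatures.} Let $\varphi=l\pi/m$, with $l$ odd and prime to $m$, and consider the real polygon $v_j=(\cos j\varphi,\sin j\varphi)$. Its matrix $B$ is circulant, with first row $(\frac12\tan\varphi,\sin\varphi,\dots,\sin(m-1)\varphi)$. For $\psi\in\frac{2\pi}m\bZ$, summing two geometric series gives the eigenvalue
\[
\frac{\tan\varphi}2+\frac{\sin\varphi}{\cos\psi-\cos\varphi}
\ =\ \frac{\tan\varphi}{2}\cdot\frac{\cos\psi+\cos\varphi}{\cos\psi-\cos\varphi}.
\]
For $l=1$, the \emph{regular} polygon, only $\psi=0$ gives a positive eigenvalue. So $\ip\cdot\cdot$ has signature $(2a,1)$. For the \emph{star} polygon, where $l$ is the odd one of $(m\pm1)/2$, we have $|\cos\varphi|\le|\cos\psi|$ for all $\psi$. So $V$ is definite.

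\emph{The walls of the regular polygon.} Let $\varphi=\pi/m$, and put $c=2\cos\varphi$ and $[s]=\sin s\varphi/\sin\varphi$. Rescale $B$ to have diagonal entries $1$. Then $B(\delta_0,\delta_s)=c\,[\,|s|\,]$ for $0<|s|<m$, and
\[
n_j=\delta_{j-1}-c\,\delta_j-c\,\delta_{j+1}+\delta_{j+2}.
\]
Thus $B(n_0,n_s)=\sum_t u_tB(\delta_0,\delta_{s+t})$, where
\[
u_0=2+2c^2,\quad u_{\pm1}=c^2-2c,\quad u_{\pm2}=-2c,\quad u_{\pm3}=1,
\]
and the other $u_t$ vanish. From $[s+1]+[s-1]=c[s]$ we get $\sum_tu_t[s+t]=(c+2)[s]$. For $0\le s\le(m-1)/2$ we have $s+3<m$, and so
\[
B(n_0,n_s)\ =\ c(c+2)[s]+u_s+2c\sum_{t>s}u_t[t-s].
\]
This equals $-(2c^2+2c-2)$ for $s=0$, zero for $s=1$, and $c^2(c+2)$ for $s=2$. It is at least $c^2(c+2)$ for $3\le s\le(m-1)/2$. Since $c>\sqrt2$,
\[
c^2(c+2)\ >\ 2c^2+2c-2\ >\ 0 .
\]
Hence the $n_j$ are spacelike and satisfy the inequalities in (N2). The vector $\delta=\sum_j\delta_j$ is timelike, and $\ip\delta{n_j}=(2c-2)B(\delta,\delta_j)>0$. So (N2) holds for the regular polygon, with $o$ a positive multiple of $\delta$.

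\emph{Approximation.} The rank of $B$ is constant, so its signature is locally constant on real polygons. Condition (N2) is open. As $F$ is dense in $F\otimes_\bQ\bR$, there is a polygon over $F$ that is near the regular polygon at the given place and near the star polygon at all the others. It is convex, $V$ is admissible, and (N2) holds. Each $\sigma_j$ fixes the timelike vector $\delta_j$, and so lies in $G(F)$.
\end{proof}

\section{Construction of the variations of Hodge structure}\label{S:vhs}

\subsection{Overview}
The goal of this section is the following result.

\begin{theorem}\label{T:vhs}
Let $v$ be a convex real polygon for which $V$ has signature $(2a,1)$. Then $W^+$ acts on a disc $\tilde\Sigma$ as a cocompact Fuchsian group, and there is a superminimal immersion $\tilde\Sigma\to\bH^{2a}$ that is equivariant for $x_j\mapsto\iota_j$.
\end{theorem}

We define the variation in \S\ref{S:conv}, compute its monodromy in \S\ref{S:mon}, and rule out branch points in \S\ref{S:branch}.

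\subsection{The convolution}\label{S:conv}
The involution $s_j$ induces the reflection of $\bH^2$ in the side of the ideal polygon from $[v_j]$ to $[v_{j+1}]$. By \eqref{E:T}, the images of $T_1,\dots,T_m$ in $\mathrm{PSL}_2(\bR)$ are standard generators of the Fuchsian group uniformizing the doubled polygon. Write that surface as $\bP^1\setminus\{t_1,\dots,t_m\}$, with all $t_j\in\bC$.

On $X=\bC\setminus\{t_1,\dots,t_m\}$, let $\mathbb L$ be the local system with fibre $\bR^2$ and monodromy $T_1,\dots,T_m$. The developing map to $\bH^2$ makes it a polarized variation of weight one. Let $\chi$ be the sign local system of $\sqrt{t-y}$ on $\{(t,y)\in X^2: t\ne y\}$, and put
\[
\mathbb V_y\ =\ H^1\big(\bP^1,j_*(\mathbb L\otimes\chi_y)\big),\qquad y\in X .
\]
By (H3), $\mathbb V$ is a polarized real variation of weight two on $X$.

\subsection{The monodromy}\label{S:mon}
The next lemma is an instance of the formulas of Dettweiler and Reiter \cite{DR}. We include the computation to fix the signs.

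\begin{lemma}\label{L:mon}
There is an isomorphism $\mathbb V_y\cong V$ under which a standard system of loops about $t_1,\dots,t_m$ acts by $r_1,\dots,r_m$.
\end{lemma}

\begin{proof}
Take a base point near $\infty$, and standard free generators $g_1,\dots,g_m,g_0$ of $\pi_1(X\setminus\{y\})$, with $g_0$ going around $y$. They act on $\bR^2$ by $T_1,\dots,T_m,-1$. By \eqref{E:T}, the loop $g_1\cdots g_mg_0$ about $\infty$ acts trivially.

Each class in $\mathbb V_y$ has a unique representing cocycle $z$ with $z(g_0)=0$. The parabolic conditions are
\[
z_j:=z(g_j)\in\bR v_j\quad(1\le j\le m),\qquad z(g_1\cdots g_mg_0)=0 .
\]
The last of these imposes two independent linear conditions. Write $z_j=\zeta(\delta_j)\,v_j/B_{jj}$. Then $z\mapsto\zeta$ embeds $\mathbb V_y$ in $(\bR^m)^*$ as a subspace of dimension $m-2$.

Moving $y$ around $t_k$ acts by Artin's automorphism \cite{Bi}. It fixes $g_j$ for $1\le j<k$, and sends
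\[
g_0\mapsto g_kg_0g_k^{-1},\quad g_k\mapsto(g_kg_0)g_k(g_kg_0)^{-1},\quad
g_j\mapsto hg_jh^{-1}\ \ (j>k),
\]
where $h=g_kg_0g_k^{-1}g_0^{-1}$. The transformed cocycle takes the value $2z_k$ on $g_0$. To restore the normalization, add the coboundary $g\mapsto(g-1)z_k$. The new value on $g_j$ is then
\[
z_j+(T_j-1)z_k\ \ (j<k),\qquad -z_k\ \ (j=k),\qquad z_j-(T_j-1)z_k\ \ (j>k).
\]
By \eqref{E:B}, this is the transformation $\zeta\mapsto\zeta\circ r_k$.

A nonzero subspace of $(\bR^m)^*$ invariant under these transformations contains some $B(\delta_k,\cdot)$, hence all of them. These functionals span a copy of $V$. Comparing dimensions, that copy is $\mathbb V_y$.
\end{proof}

By absolute irreducibility, the polarization of $\mathbb V$ is a multiple of $B$. Its indices of inertia are $2h^{2,0}$ and $h^{1,1}$, and they are also $2a$ and $1$. So the Hodge numbers are $(a,1,a)$.

Twist $\mathbb V$ by the sign local system of $\prod_j(y-t_j)^{1/2}$. The local monodromy becomes $\iota_j$ at $t_j$ and trivial at $\infty$. Let $\tilde\Sigma$ be the universal cover of the orbifold $\bP^1$ with cone points of order two at the $t_j$. Its deck group is $W^+$. By (H1), the period map extends to an equivariant horizontal holomorphic map $\tilde\Sigma\to D$. Let $\tilde f:\tilde\Sigma\to\bH^{2a}$ be its projection.

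\subsection{Proof of Theorem \ref{T:vhs}}\label{S:branch}
It remains to show that $\tilde f$ is an immersion. Let $\Sigma=W'\backslash\tilde\Sigma$, and let $p:\Sigma\to\bP^1$ be the Galois cover, of degree $N=2^{m-1}$. Then
\[
\deg K_\Sigma=N(\tfrac m2-2)=N(a-\tfrac12).
\]
At a ramification point, the stabilizer preserves the Hodge structure and acts by a conjugate of some $\iota_j$. The only timelike line preserved by $\iota_j$ is $\bR\delta_j$. So the stabilizer acts by $+1$ on $H^{1,1}$ and by $-1$ on the fibre of $E$. It also acts by $-1$ on the fibre of $K_\Sigma$. Hence $E\otimes K_\Sigma^{-1}=p^*\cE$ for a rank $a$ bundle $\cE$ on $\bP^1$, and $\theta$ descends to a map $\cE\to\cO$.

Split $\cE=\bigoplus_i\cO(e_i)$. By (H2) we have $e_i+a-\frac12\ge0$, so $e_i\ge1-a$ and $h^0(\cE(a-1))\ge a$. A nonzero section of $\cE(a-1)$ defines a line subsheaf of $E$ of degree $N/2>0$. By (H2) again, $\theta$ does not annihilate it. Therefore
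\[
\theta:\ H^0(\cE(a-1))\ \longrightarrow\ H^0(\cO(a-1))
\]
is injective. The target has dimension $a$, so the map is bijective. Since $\cO(a-1)$ is globally generated, $\theta$ is everywhere surjective, and \eqref{E:imm} completes the proof. \qed

\begin{RE}
The proof shows that every $e_i$ equals $1-a$, so $\deg E=aN/2$. For $a=2$ we have $N=64$, $\deg K_\Sigma=96$ and $\deg E=64$. The normal bundle $H^{0,2}/T\Sigma$ therefore has degree $32$.
\end{RE}

\section{Construction of the closed manifolds}\label{S:closed}

\subsection{Overview}
In this section $(n_j,\sigma_j)$ is any necklace in an admissible space of signature $(n,1)$, with $n\ge4$.

\begin{theorem}\label{T:glue}
The homomorphism $\rho$ is injective, and $\rho(W')$ is contained in a torsion-free cocompact lattice $\Gamma\subset G(F)$.
\end{theorem}

The proof requires an arithmetic manifold in which the $H_j$ project to hypersurfaces that meet only as they do in the necklace, and on which the $\sigma_j$ act.

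\begin{proposition}\label{P:cover}
For every $r\ge0$ there are a torsion-free arithmetic lattice $\Gamma_1\subset G(F)$ and subgroups $Q_j\subset\Gamma_1$ such that
\begin{enumerate}
\item[(a)] $Q_j$ fixes $n_j$, acts cocompactly on $H_j$, and is normalized by $\sigma_j$;
\item[(b)] if $g\in\Gamma_1$ and $d(H_i,gH_j)\le r$, then $g\in Q_iQ_j$.
\end{enumerate}
\end{proposition}

We obtain this by two applications of the next lemma, a combination theorem of the kind developed by Baker and Cooper \cite{BC}.

\begin{lemma}\label{L:comb}
Let $A_1,\dots,A_s$ be complete totally geodesic subspaces of a hyperbolic space, and let $r\ge0$. There is $R>0$ with the following property. Let $\Delta$ be an arithmetic lattice as in \S\ref{S:lat}, and let $Q_i\subset\Delta$ be subgroups such that $Q_i$ preserves $A_i$ and acts cocompactly on it. Assume that
\begin{enumerate}
\item[$(*)$] if $j,k\ne i$ and $q\in Q_i$, and a ball of radius $R$ meets $A_i$, $A_j$ and $qA_k$, then $q\in(Q_i\cap Q_j)(Q_i\cap Q_k)$.
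\end{enumerate}
Then some finite index subgroup $\Delta'\subset\Delta$ contains all the $Q_i$ and satisfies
\begin{equation}\label{E:sep}
g\in\Delta',\quad d(A_i,gA_j)\le r\quad\Longrightarrow\quad g\in Q_iQ_j .
\end{equation}
\end{lemma}

\subsection{Proofs}

\begin{proof}[Proof of Lemma \ref{L:comb}]
Since quadrilaterals are thin, the segments from $A_i$ to $A_j$ stay uniformly close to $A_i\cup A_j$. So there is $b\ge1$, depending only on the subspaces, such that each of these segments has a point within $b/2$ of both $A_i$ and $A_j$.

Let $J$ be the group generated by the $Q_i$. Form a graph $\mathcal G$ whose vertices are the triples $(i,gQ_i,x)$ with $g\in J$ and $x\in gA_i$. Join two vertices when their cosets intersect and their points are at most $b$ apart.

Suppose that the cosets of two vertices $\xi,\xi'$ intersect, and let $x,x'$ be their points. By the choice of $b$, we can walk along the first subspace, cross once, and walk along the second. This gives
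\begin{equation}\label{E:qi}
d_{\mathcal G}(\xi,\xi')\ \le\ d(x,x')/b+4 .
\end{equation}
In particular $\mathcal G$ is connected.

Among cosets whose subspaces meet a given ball of radius $R$, the relation of intersecting is transitive. Indeed, after a translation the only case to check is that of $Q_j$, $Q_i$, $qQ_k$, with $q\in Q_i$ and $j,k\neq i$. Writing $q=q'q''$ as in $(*)$, we find $q'\in Q_j\cap qQ_k$. Take $R=bL+1$, with $L$ to be chosen. Then vertices at distance at most $L$ have intersecting cosets. By \eqref{E:qi}, the points $y_0,\dots,y_l$ of any geodesic in $\mathcal G$ satisfy
\[
b(|u-u'|-4)\ \le\ d(y_u,y_{u'})\ \le\ b\,|u-u'|\qquad\text{for }|u-u'|\le L .
\]
The local-to-global principle for quasigeodesics and the Morse lemma \cite[Ch.~3]{CDP} give constants $L_0$ and $\lambda$, depending only on $b$, with the following property. If $L\ge L_0$, then $d(y_0,y_l)\ge l/\lambda-\lambda$, and the segment $[y_0,y_l]$ lies within $\lambda$ of $\{y_u\}$. Choose $L\ge\max\{L_0,\lambda(r+1+\lambda)\}$.

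Then $\bigcup_iJA_i$ is quasiconvex, so $J$ is convex cocompact. Moreover, if $g\in J$ and $d(A_i,gA_j)\le r$, then two vertices with cosets $Q_i$ and $gQ_j$ lie within distance $L$. These cosets intersect, so $g\in Q_iQ_j$.

By cocompactness, the $g\in\Delta$ with $d(A_i,gA_j)\le r$ form finitely many double cosets $Q_igQ_j$. By (A1), some finite index subgroup $\Delta'\supset J$ omits all those that are not contained in $J$. This $\Delta'$ satisfies \eqref{E:sep}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:cover}]
Let $\Delta\subset G(F)$ be a torsion-free arithmetic lattice, and let $\Delta_j$ be the stabilizer of $n_j$. It is an arithmetic lattice acting on $H_j$. Likewise $\Delta_j\cap\Delta_{j+1}$ is one acting on the corner $C_j=H_j\cap H_{j+1}$.

\emph{Constants.} Let $R$ be given by Lemma \ref{L:comb} for $H_1,\dots,H_m$ and $r$. A point within $R$ of both $H_j$ and $H_{j+1}$ is within $2R$ of $C_j$. The points within $R$ of two distant hyperplanes form a compact set. Choose $b\ge2R$ so that every point of this set is within $b$ of every corner. Finally, let $R_j$ be given by Lemma \ref{L:comb} for the pair $C_{j-1},C_j\subset H_j$ and the distance $2b$.

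\emph{Corner groups.} The points of $H_j$ within $R_j$ of both $C_{j-1}$ and $C_j$ form a compact set $Z_j$. By residual finiteness, there is a finite index subgroup $\Lambda_j\subset\Delta_j\cap\Delta_{j+1}$ whose nontrivial elements move each of $Z_j$ and $Z_{j+1}$ off itself. The finite group $\langle\sigma_j,\sigma_{j+1}\rangle$ commensurates $\Lambda_j$. Intersecting conjugates, we may assume that it normalizes $\Lambda_j$. Note that $\Lambda_{j-1}\cap\Lambda_j=1$, since its elements fix the Lorentzian plane spanned by $n_{j-1}$ and $n_{j+1}$.

\emph{Wall groups.} The pair $\Lambda_{j-1},\Lambda_j\subset\Delta_j$ satisfies $(*)$ with radius $R_j$. Indeed, if $x$ is the centre of the ball, then $x$ and $q^{-1}x$ both lie in $Z_j$, so $q=1$. Let $\Delta_j'$ be the subgroup furnished by Lemma \ref{L:comb}, and put
\[
Q_j\ =\ \Delta_j'\cap\sigma_j\Delta_j'\sigma_j .
\]
Then (a) holds, and $Q_j$ contains $\Lambda_{j-1}$ and $\Lambda_j$. Also
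\begin{equation}\label{E:wall}
q\in Q_j,\quad \mu,\nu\in\{j-1,j\},\quad d(C_\mu,qC_\nu)\le2b
\quad\Longrightarrow\quad q\in\Lambda_\mu\Lambda_\nu .
\end{equation}

\emph{The lattice.} By Lemma \ref{L:comb}, it suffices to check $(*)$ for the $Q_j$ with radius $R$. Let $q\in Q_i$ and $j,k\ne i$, and let $x$ be within $R$ of $H_i$, $H_j$ and $qH_k$. Call $\mu\in\{i-1,i\}$ \emph{allowed for $j$} if either $C_\mu=H_i\cap H_j$, or $j$ is distant from $i$. If $\mu$ is allowed for $j$ and $\nu$ for $k$, then $x$ is within $b$ of both $C_\mu$ and $qC_\nu$. So $q\in\Lambda_\mu\Lambda_\nu$ by \eqref{E:wall}.

If $j$ and $k$ are both adjacent to $i$, this is the conclusion of $(*)$. If only one of them is, take $\mu=\nu$ to get that conclusion. If neither is, then $q\in\Lambda_{i-1}\cap\Lambda_i=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:glue}]
Let $P=\{x\in\bH^n:\ip x{n_j}\ge0\text{ for all }j\}$. By (N2), the orthogonal projection of $o$ to $H_j$ lies strictly inside all the other half-spaces. Distant hyperplanes miss $H_j$, so the facet $P\cap H_j$ is cut out by $n_{j-1}$ and $n_{j+1}$ alone. It is therefore preserved by $\sigma_j$, and its interior contains a point $o_j$ fixed by $\sigma_j$.

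\emph{Injectivity.} Glue $W\times P$ by $(w,x)\sim(ww_j,\sigma_jx)$ for $x\in P\cap H_j$. Four right angles meet at each corner, and disjoint facets are a positive distance apart. So the result is a connected complete hyperbolic manifold. The map $(w,x)\mapsto\rho(w)x$ is a local isometry to $\bH^n$, hence an isometry. Thus $\rho$ is injective.

\emph{Cutting.} Apply Proposition \ref{P:cover} with $r=2\max_jd(o,o_j)$, and let $M_1=\Gamma_1\backslash\bH^n$. By (a) and (b), each $S_j=Q_j\backslash H_j$ is an embedded cooriented hypersurface in $M_1$. Distant ones are disjoint, and $S_j$ meets $S_{j+1}$ orthogonally, exactly along the image of $C_j$. Cut $M_1$ along all the $S_j$. This gives a compact hyperbolic manifold $Y$ with right-angled corners. Its boundary of type $j$ consists of two copies of $S_j$, each cut along $S_{j\pm1}$.

\emph{Regluing.} The involution $\sigma_j$ normalizes $Q_j$ and fixes $n_{j\pm1}$. So it induces an involution of $S_j$ that preserves $S_j\cap S_{j\pm1}$, with coorientations. Applying it to both copies gives an isometric involution $\tau_j$ of the boundary of type $j$. On their common corners $\tau_j$ and $\tau_{j+1}$ commute, because they are induced by $\sigma_j$ and $\sigma_{j+1}$ acting on $C_j$. Let $\varepsilon_1,\dots,\varepsilon_m$ be the basis of $(\bZ/2)^m$, and glue $Y\times(\bZ/2)^m$ by
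\[
(x,\varepsilon)\ \sim\ (\tau_jx,\varepsilon+\varepsilon_j)\qquad\text{for $x$ in the boundary of type $j$.}
\]
Faces are identified in pairs, and corners in cycles of four with trivial return map. The result is therefore a closed hyperbolic manifold. Let $\Gamma$ be the holonomy group of the component containing $(o,0)$. It is a torsion-free cocompact lattice. All transition maps lie in the group generated by $\Gamma_1$ and the $\sigma_j$, so $\Gamma\subset G(F)$.

\emph{The subgroup.} By (b), a translate $gH_j$ that meets the closed ball of radius $r/2$ about $o$ equals $H_j$. So the segment $[o,o_j]$ projects to a path in $Y$ that meets the boundary only at its endpoint. Follow this path in the copy $\varepsilon$, and return along it in the copy $\varepsilon+\varepsilon_j$. This joins $(o,\varepsilon)$ to $(o,\varepsilon+\varepsilon_j)$, with transition map $\sigma_j$. A word in the $w_j$ representing $w\in W'$ contains each letter an even number of times. It therefore defines a loop with holonomy $\rho(w)$. Hence $\rho(W')\subset\Gamma$.
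\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Take the polygon of Proposition \ref{P:neck}. Its necklace has $\rho(x_j)=\iota_j$. Let $\Gamma$ be the orientation preserving subgroup of the lattice in Theorem \ref{T:glue}. It contains $\rho(W')$, because $\det\iota_j=1$. The immersion of Theorem \ref{T:vhs} descends to a superminimal immersion
\[
f:\ \Sigma=W'\backslash\tilde\Sigma\ \longrightarrow\ \Gamma\backslash\bH^{2a},
\]
and $f_*=\rho|_{W'}$ is injective. By Proposition \ref{P:alg} and (A2), $\rho(W^+)$ is Zariski dense in $\SO(2a,1)$. So is its finite index subgroup $\rho(W')$. This proves (a).

Let $F'$ be the adjoint trace field of a finite index subgroup of $\Gamma$. Then $F'\subset F$. If $F'\ne F$, some other real embedding of $F$ is the identity on $F'$. The form is definite at that embedding, so the adjoint traces of the subgroup are bounded. But they are unbounded on the powers of a loxodromic element. This proves (b). \qed

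\section{Arithmetic examples}\label{S:arith}

In low dimensions, hypergeometric groups give examples with integral monodromy.

\begin{proposition}
For $a=2,3,4$, there is a closed arithmetic hyperbolic $2a$--manifold, defined over $F=\bQ(\sqrt5)$, that admits a superminimal map from a closed Riemann surface with Zariski dense monodromy.
\end{proposition}

\begin{proof}
Consider the hypergeometric local system of rank $2a+1$ with exponents $\alpha=\frac1{60}(\{0\}\cup\pm\mathcal A)$ and $\beta=\frac1{60}(\{30\}\cup\pm\mathcal B)$, where:
\[
\begin{array}{c|c|c|c}
a&\mathcal A&\mathcal B&\mathcal B'\\ \hline
2&12,24&14,26&2,22\\
3&5,15,25&14,18,26&2,6,22\\
4&3,9,21,27&8,14,26,28&2,4,16,22
\end{array}
\]
Both $\alpha$ and $\beta$ are stable under the units of $\bZ/60$ that are congruent to $\pm1$ modulo $5$. By \cite{BH}, the monodromy group is an absolutely irreducible, self-dual subgroup of $\mathrm{GL}_{2a+1}(\cO_F)$. As the rank is odd, it preserves a quadratic form over $F$.

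The nontrivial automorphism of $F$ multiplies the exponents by $7$. This preserves $\pm\mathcal A$ and replaces $\pm\mathcal B$ by $\pm\mathcal B'$. The conjugate exponents interlace, so the conjugate form is definite \cite{BH}.

By \cite{Fe}, the local system itself underlies a complex variation of Hodge structure. Up to a shift, its Hodge numbers count the indices $k$ with a given value of $\#\{j:\alpha_j<\beta_k\}-k$, the exponents being listed in increasing order in $[0,1)$. In each row they are $(a,1,a)$. A variation on an irreducible local system is unique up to a shift, so this one is real of weight two. Thus the form is admissible, and a finite index subgroup of the monodromy group lies in a torsion-free cocompact arithmetic lattice.

The local monodromies have finite order. Those at $0$ and $\infty$ have distinct roots of unity as eigenvalues, and the one at $1$ is a reflection. On the corresponding finite cover they are therefore trivial, and the variation extends over the punctures by (H1). Zariski density follows from (A2).
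\end{proof}

\begin{thebibliography}{BDHH}
\bibitem[Ag]{Ag} I.~Agol, \emph{Systoles of hyperbolic 4-manifolds}, arXiv:math/0612290.
\bibitem[BC]{BC} M.~Baker and D.~Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. 1 (2008).
\bibitem[BL]{BL} G.~Baldi and Y.~H.~J.~Lam, \emph{Murphy's law in non-abelian Hodge theory}, arXiv:2608.02875.
\bibitem[BT]{BT} M.~Belolipetsky and S.~Thomson, \emph{Systoles of hyperbolic manifolds}, Algebr. Geom. Topol. 11 (2011).
\bibitem[BHW]{BHW} N.~Bergeron, F.~Haglund and D.~Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011).
\bibitem[BH]{BH} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).
\bibitem[Bi]{Bi} J.~Birman, \emph{Braids, links, and mapping class groups}, Ann. of Math. Stud. 82, 1974.
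\bibitem[BDHH]{BDHH} I.~Biswas, S.~Dumitrescu, L.~Heller and S.~Heller, \emph{On the existence of holomorphic curves in compact quotients of $\mathrm{SL}(2,\bC)$}, preprint, 2021.
\bibitem[Bro]{Bro} S.~Bronstein, \emph{Almost-Fuchsian structures on disk bundles over a closed surface}, preprint, 2023.
\bibitem[Br]{Br} R.~Bryant, \emph{Conformal and minimal immersions of compact surfaces into the 4-sphere}, J. Differential Geom. 17 (1982).
\bibitem[Ca]{Ca} E.~Calabi, \emph{Minimal immersions of surfaces in Euclidean spheres}, J. Differential Geom. 1 (1967).
\bibitem[CT]{CT} J.~Carlson and D.~Toledo, \emph{Non-geodesic variations of Hodge structure of maximum dimension}, preprint, 2017.
\bibitem[CG]{CG} S.~S.~Chen and L.~Greenberg, \emph{Hyperbolic spaces}, in Contributions to Analysis, Academic Press, 1974.
\bibitem[CDP]{CDP} M.~Coornaert, T.~Delzant and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, 1990.
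\bibitem[DR]{DR} M.~Dettweiler and S.~Reiter, \emph{Middle convolution of Fuchsian systems and the construction of rigid differential systems}, J. Algebra 318 (2007).
\bibitem[DS]{DS} M.~Dettweiler and C.~Sabbah, \emph{Hodge theory of the middle convolution}, Publ. RIMS 49 (2013).
\bibitem[Fe]{Fe} R.~Fedorov, \emph{Variations of Hodge structures for hypergeometric differential operators and parabolic Higgs bundles}, Int. Math. Res. Not. (2018).
\bibitem[FMS]{FMS} E.~Fuchs, C.~Meiri and P.~Sarnak, \emph{Hyperbolic monodromy groups for the hypergeometric equation and Cartan involutions}, J. Eur. Math. Soc. 16 (2014).
\bibitem[Gr]{Gr} P.~Griffiths, \emph{Periods of integrals on algebraic manifolds, III}, Publ. Math. IH\'ES 38 (1970).
\bibitem[GRT]{GRT} P.~Griffiths, C.~Robles and D.~Toledo, \emph{Quotients of non-classical flag domains are not algebraic}, Algebr. Geom. 1 (2014).
\bibitem[GLT]{GLT} M.~Gromov, H.~B.~Lawson and W.~Thurston, \emph{Hyperbolic 4-manifolds and conformally flat 3-manifolds}, Publ. Math. IH\'ES 68 (1988).
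\bibitem[Ka]{Ka} N.~Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139, 1996.
\bibitem[Ku]{Ku} N.~Kuiper, \emph{Hyperbolic 4-manifolds and tesselations}, Publ. Math. IH\'ES 68 (1988).
\bibitem[LM]{LM} J.~Loftin and I.~McIntosh, \emph{The moduli spaces of equivariant minimal surfaces in $\bR\bH^3$ and $\bR\bH^4$ via Higgs bundles}, Geom. Dedicata 201 (2019).
\bibitem[MRS]{MRS} B.~Martelli, S.~Riolo and L.~Slavich, \emph{Compact hyperbolic manifolds without spin structures}, Geom. Topol. 24 (2020).
\bibitem[Sa]{Sa} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).
\bibitem[Sc]{Sc} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem[Zu]{Zu} S.~Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).
\end{thebibliography}

\end{document}
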